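\documentclass{amsart}

\usepackage[T1]{fontenc}
\usepackage{fullpage}
\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\def\R{\mathbb{R}}
\def\cF{\mathcal{F}}
\def\cS{\mathcal{S}}
\newcommand{\bs}[1]{\boldsymbol{#1}}

\title{Sierksma's conjecture fails outside the max-plus world}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Sierksma conjectured that $(d+1)(q-1)+1$ points in $\R^d$ always have at least $((q-1)!)^d$ Tverberg partitions into $q$ parts. Gaubert and Meunier proved this for max-plus convexity. We show that it is false for ordinary convexity: whenever $q$ is not a prime power, the bound fails in all large dimensions, by a factor exponential in $d$. We also show that, for any fixed $q\geq 3$, the conjecture holds in all dimensions if and only if its extension to continuous maps does.
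\end{abstract}

\maketitle

\section{Introduction}

We begin by recalling Tverberg's theorem and the counting problem attached to it.

\begin{theorem}[Tverberg's theorem \cite{Tv}]
Any $(d+1)(q-1)+1$ points in $\R^d$ can be partitioned into $q$ parts whose convex hulls share a point.
\end{theorem}

Such a partition is a {\em Tverberg partition}. In 1979 Sierksma \cite{Si} predicted how few of them there can be.

\medskip

\paragraph{\bf Conjecture} (Sierksma's Dutch cheese conjecture) Any $(d+1)(q-1)+1$ points in $\R^d$ admit at least $((q-1)!)^d$ unordered Tverberg partitions into $q$ parts.

\medskip

Gaubert and Meunier \cite{GM} proved this statement with max-plus convex hulls in place of ordinary ones, and left the ordinary case open. In that case the bound is attained by many configurations \cite{Wh,BLN}. Apart from $q=2$ and $d=1$, it has been confirmed only for $(q,d)=(3,2)$, by Hell \cite{He08} and again by Sober\'on \cite{So}. Lower bounds exponential in $d$ were found by Vu\v{c}i\'c and \v{Z}ivaljevi\'c \cite{VZ} for prime $q$, by Hell \cite{He07} for prime powers, and by M.~and P.~Blagojevi\'c \cite{BB} for all $q\geq3$. A recent preprint \cite{As} gives the lower bound $e^{-Cqd}((q-1)!)^d$, with $C$ an absolute constant. Our main result is that a factor exponential in $d$ is really lost.

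\begin{theorem}\label{thm:main}
Suppose that $q\geq 2$ is not a prime power. There is a $\kappa>0$ such that, for every sufficiently large $d$, some set of $(d+1)(q-1)+1$ points in $\R^d$ has at most
$$e^{-\kappa d}\,((q-1)!)^d$$
unordered Tverberg partitions into $q$ parts. The points can be taken in general position.
\end{theorem}

Thus the conjecture is false, already for $q=6$, and the theorem of \cite{GM} does not extend to ordinary convexity. This also rules out the signed count announced in the preprint \cite{Sa97}, which would have implied the conjecture.

We do not settle the case of prime powers, but we show that convexity plays no role in it. Put $N=(d+1)(q-1)$. A Tverberg partition of a continuous map $f:\Delta^N\to\R^d$ is a partition of the vertices of the simplex $\Delta^N$ into $q$ parts which span faces whose images share a point.

\begin{theorem}\label{thm:equiv}
Fix $q\geq3$. Sierksma's conjecture holds for this $q$ and all $d$ if and only if, for all $d$, every continuous map $\Delta^{(d+1)(q-1)}\to\R^d$ has at least $((q-1)!)^d$ unordered Tverberg partitions.
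\end{theorem}

As in Sarkaria's proof of Tverberg's theorem \cite{Sa92}, we view Tverberg partitions as solutions of linear equations whose unknowns lie on $q$ rays. Section \ref{sec:gate} describes a small system of this kind, the {\em gate}. It has exactly as many solutions as the conjecture allots to it, but their average is a nonlinear function of the right-hand side. In Section \ref{sec:stone} we show that compositions of this function approximate every equivariant map, much as in the approximation theorems for neural networks \cite{Cy}.

When $q$ is not a prime power, a theorem of \"Ozaydin \cite{Oz}, recalled in Section \ref{sec:oz}, supplies an equivariant map without zeros. The same theorem underlies the counterexamples to the topological Tverberg conjecture due to Mabillard and Wagner \cite{MW} and Frick \cite{Fr}; those maps are necessarily not affine. In Section \ref{sec:cheese} we compute \"Ozaydin's map with many copies of the gate and require the result to vanish. By the law of large numbers, only an exponentially small share of the solutions of the gates survives, which proves Theorem \ref{thm:main}. Theorem \ref{thm:equiv} is proved in the last section.

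\bigskip

\paragraph{\bf Notation: } Throughout, $q\geq3$, the elements of $[q]=\{1,\ldots,q\}$ are called {\em colors}, and $G$ is the symmetric group on $[q]$. Vectors are in bold type. The group $G$ acts on $W=\R^q/\R(1,\ldots,1)$. We write $\bs e_1,\ldots,\bs e_q$ both for the standard basis of $\R^q$ and for its image in $W$, where $\sum_b\bs e_b=\bs 0$. All spaces carry fixed norms. For a real number $\tau$ we put $\tau^+=\max(\tau,0)$ and $\tau^-=\max(-\tau,0)$.

\section{The conic version and the gate}\label{sec:gate}

An {\em unknown} is an expression $\bs u=t\bs e_b$, with a {\em magnitude} $t\geq0$ and a color $b$. It has a color even when $t=0$. A {\em system} consists of $d+1$ linear equations in $W$, with real coefficients, in $(d+1)(q-1)+1$ unknowns:
$$\sum_i a_{j,i}\,\bs u_i=\bs 0,\qquad j=1,\ldots,d+1.$$
A coloring of the unknowns is {\em good} if the system has a solution with these colors whose magnitudes are not all zero. The system is {\em pointed} if some linear form is positive on all the columns $\bs a_i=(a_{j,i})_j\in\R^{d+1}$.

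The equations say that $\sum_{i:\,b_i=b}t_i\bs a_i$ does not depend on $b$. In a pointed system, we may rescale the columns so that they lie in an affine hyperplane missing the origin. They become a family of $(d+1)(q-1)+1$ points in $\R^d$, whose ordered Tverberg partitions are exactly the good colorings. By compactness, a small perturbation of the points creates no new Tverberg partition, so we can make them distinct and put them in general position. It is therefore enough to construct pointed systems with few good colorings.

\smallskip

The {\em gate} with {\em input} $\bs z\in W$ consists of the following three equations in $3(q-1)$ unknowns:
\begin{align}
\bs v_1+\cdots+\bs v_{q-1}&=\bs z,\label{g1}\\
\bs v_1+2\bs v_2+2\bs y_1-\bs y_2+\bs w_1+\cdots+\bs w_{q-2}&=\bs 0,\label{g2}\\
2\bs v_1+\bs v_2-\bs y_1+\bs y_2+\bs w'_1+\cdots+\bs w'_{q-2}&=\bs 0.\label{g3}
\end{align}
When the left-hand sides are added with weights $1,2,3$, every unknown gets a positive coefficient. The {\em output} of a solution is
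$$\bs o=-\binom{q-1}{2}\Big(2(q-1)^2\bs y_1+(q+4)\bs v_1+2(q+1)\bs v_2\Big)\in W.$$

The {\em walls} are the hyperplanes $z_b-z_a=\rho(z_{b'}-z_a)$ of $W$, where $a,b,b'$ are distinct colors and $\rho\in\{\frac12,\frac45,1,2\}$. A vector lying on no wall is {\em regular}, and the connected components of the set of regular vectors are the {\em chambers}. Put $h_b=z_b-\min_az_a$, and define
$$\psi(s,s')=\big(\min(2s-s',\,2s'-s)\big)^+,\qquad
\bs A(\bs z)=\sum_{b<b'}\psi(h_b,h_{b'})\,(\bs e_b+\bs e_{b'}).$$
The function $\psi$ is symmetric, and it vanishes if one of its arguments does. The map $\bs A:W\to W$ is equivariant and Lipschitz, and it is linear on each closed chamber. Finally, put $K=((q-1)!)^3$.

\begin{lemma}\label{lem:gate}
\textup{(i)} There is a constant $C$ such that all magnitudes in any solution of the gate are at most $C\|\bs z\|$.

\textup{(ii)} For $\bs z$ in a given chamber, the gate has exactly $K$ solutions. Their colorings are distinct and depend only on the chamber, and each solution is a linear function of $\bs z$.

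\textup{(iii)} For regular $\bs z$, the average of the $K$ outputs is $\bs A(\bs z)$.
\end{lemma}

\begin{proof}
Write $\bs y_j=t_j\bs e_{c_j}$. Let $\bs\ell_1$ and $\bs\ell_2$ be the sums of the first four terms of \eqref{g2} and \eqref{g3}, computed in $\R^q$. The unknowns $\bs w_c$ miss at least two colors. Hence \eqref{g2} can be solved for them if and only if the largest entry of $\bs\ell_1$ is attained at least twice, and they must then raise all entries to this value. If it is attained exactly twice, there are $(q-2)!$ ways of doing so, all with positive magnitudes. The same holds for \eqref{g3}. Likewise, since the $\bs v_c$ miss a color, \eqref{g1} says that $\sum_c\bs v_c=\sum_bh_b\bs e_b$ in $\R^q$.

\smallskip

(i) By homogeneity and compactness, it suffices to show that $\bs z=\bs 0$ forces all magnitudes to vanish. In this case the $\bs v_c$ vanish. Each $\bs\ell_j$ then has at most one positive entry, and hence none. Summing the entries gives $2t_1\leq t_2\leq t_1$. So $t_1=t_2=0$, and the remaining magnitudes vanish too.

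\smallskip

(ii) For regular $\bs z$, exactly $q-1$ of the $h_b$ are positive. So \eqref{g1} has $(q-1)!$ solutions, obtained by listing the nonzero vectors $h_b\bs e_b$ in any order. Fix one, with $\bs v_1=s\bs e_b$ and $\bs v_2=s'\bs e_{b'}$, where $b\neq b'$ and $s,s'>0$. Put
$$\delta_1=s-2s',\qquad\delta_2=2s-s',\qquad P_1=\max(s,2s'),\qquad P_2=\max(2s,s').$$
The four numbers $\delta_1$, $\delta_2$, $\delta_1+\delta_2=3(s-s')$ and $\delta_1+2\delta_2=5s-4s'$ are nonzero, and their signs are constant on the chamber.

Call $b,b'$ the {\em inner} colors and the others {\em outer}. If $c_j$ is inner, write $\bs y_j=\bs\pi(\tau_j)$, where $\bs\pi(\tau)=\tau^+\bs e_{b'}+\tau^-\bs e_b$. If $c_j$ is outer, put $\tau_j=0$. Then
$$\ell_1(b)-\ell_1(b')=\delta_1-2\tau_1+\tau_2,\qquad \ell_2(b)-\ell_2(b')=\delta_2+\tau_1-\tau_2 .$$
One of $b,b'$ differs from $c_2$, so one of $\ell_1(b),\ell_1(b')$ is positive. The entries of $\bs\ell_1$ outside $\{b,b',c_1\}$ are at most $0$. The same holds for $\bs\ell_2$ and $\{b,b',c_2\}$. The condition on $\bs\ell_j$ therefore reads as follows.
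\begin{itemize}
\item If $c_j$ is inner, it is $\ell_j(b)=\ell_j(b')$.
\item If $c_j$ is outer and $\ell_j(b)\neq\ell_j(b')$, it is $\ell_j(c_j)=\max(\ell_j(b),\ell_j(b'))$.
\end{itemize}
Solving these conditions gives the following table.
$$\renewcommand{\arraystretch}{1.3}
\begin{array}{l|c|l|l}
c_1,\ c_2&\text{number}&\bs y_1&\bs y_2\\ \hline
\text{outer, distinct}&(q-2)(q-3)&t_1=P_1/2&t_2=P_2\\
\text{outer, equal}&q-2&t_1=P_1+P_2&t_2=P_1+2P_2\\
\text{outer, inner}&q-2&t_1=\frac14(s+2s'-|\delta_2|+|\delta_1+\delta_2|)&\tau_2=\delta_2\\
\text{inner, outer}&q-2&\tau_1=\delta_1/2&t_2=\max(\ell_2(b),\ell_2(b'))\\
\text{inner, inner}&1&\tau_1=\delta_1+\delta_2&\tau_2=\delta_1+2\delta_2
\end{array}$$
Whenever $c_j$ is outer, the difference $\ell_j(b)-\ell_j(b')$ is one of $\delta_1$, $\delta_2$, $\delta_1+\delta_2$, $\frac12(\delta_1+2\delta_2)$. It is thus nonzero, and the table is complete. In every row $t_1$ and $t_2$ are positive, and each maximum is attained exactly twice. The table lists $(q-1)^2$ solutions $(\bs y_1,\bs y_2)$, with distinct pairs of colors. The gate therefore has
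$$(q-1)!\,(q-1)^2\,((q-2)!)^2=K$$
solutions. Their colors, and the linear formulas for their magnitudes, are determined by the signs above.

\smallskip

(iii) Keep $\bs v_1,\bs v_2$ fixed and put $\bs E=\bs e_b+\bs e_{b'}$. In $W$, the vectors $\bs e_c$ with $c$ outer add up to $-\bs E$. So the sum of $\bs y_1$ over the table is
$$-\Big(\frac{q-1}2P_1+P_2+\frac{s+2s'-|\delta_2|+|\delta_1+\delta_2|}4\Big)\bs E+(q-2)\,\bs\pi(\delta_1/2)+\bs\pi(\delta_1+\delta_2).$$
Substitute $2P_1=s+2s'+|\delta_1|$, $2P_2=2s+s'+|\delta_2|$ and $2\bs\pi(\tau)=|\tau|\bs E+\tau(\bs e_{b'}-\bs e_b)$. The sum becomes
$$-\frac q2(\bs v_1+2\bs v_2)-(2\bs v_1+\bs v_2)-\frac{|\delta_1|+|\delta_2|-|\delta_1+\delta_2|}4\,\bs E .$$
Since $\delta_1<\delta_2$, we have $|\delta_1|+|\delta_2|-|\delta_1+\delta_2|=2\psi(s,s')$. The average output, given $\bs v_1$ and $\bs v_2$, is therefore $\binom{q-1}2\psi(s,s')\bs E$. Averaging over the $\binom{q-1}2$ possible pairs $\{b,b'\}$ gives $\bs A(\bs z)$.
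\end{proof}

\section{An approximation theorem}\label{sec:stone}

Let $X=G^{*m}$ be the join of $m$ copies of the discrete set $G$. A point of $X$ is a sequence $x=(t_i,g_i)_{i\in[m]}$ with $t_i\geq0$, $\sum_i t_i=1$ and $g_i\in G$, where $g_i$ is forgotten if $t_i=0$. The group $G$ acts freely on $X$ by left multiplication. The {\em coordinate maps} of $X$ are
$$\bs u_{i,c}(x)=t_i\bs e_{g_i(c)}\in W,\qquad i\in[m],\ c\in[q].$$
At each point of $X$ their values span $W$.

Let $\cF$ be the smallest vector space of maps $X\to W$ that contains the coordinate maps and is closed under $\bs z\mapsto\bs A(\bs z)$. Its elements are continuous, piecewise linear and equivariant.

\begin{theorem}\label{thm:approx}
Every continuous equivariant map $\bs\Phi:X\to W$ is a uniform limit of elements of $\cF$.
\end{theorem}

The proof rests on Stone's lattice theorem \cite{St}: if a family of continuous real functions on a compact space is closed under $\max$ and $\min$, and if a continuous function agrees at each pair of points with some member of the family, then this function is a uniform limit of members.

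For $i\in[m]$, let $\cS_i$ be the set of continuous invariant functions $\phi:X\to\R$ such that $|\phi|\leq Mt_i$ for some constant $M$, and such that $\phi\,\bs e_{g_i(c)}\in\cF$ for every $c$. It is a vector space containing $t_i$.

\begin{lemma}\label{lem:lattice}
The space $\cS_i$ is closed under $\max$ and $\min$. For $j\neq i$, $\gamma>0$ and $c,c'\in[q]$, it contains
$$\chi=\psi(t_i,\gamma t_j)\qquad\text{and}\qquad\chi\cdot 1[g_i(c)=g_j(c')],$$
where $1[\cdot]$ denotes an indicator. Every continuous invariant function vanishing on $\{t_i=0\}$ is a uniform limit of elements of $\cS_i$.
\end{lemma}

\begin{proof}
We use two identities. For $s,s'\geq0$,
$$\bs A(s\bs e_b+s'\bs e_{b'})=\psi(s,s')\,1[b\neq b']\,(\bs e_b+\bs e_{b'}),\qquad\text{and}\qquad\sum_{b':\,b'\neq b}(\bs e_b+\bs e_{b'})=(q-2)\bs e_b .$$

Let $\phi$ be continuous and invariant with $|\phi|\leq Mt_i$, and suppose that $\phi\bs e_b\in\cF$ for just one $c$, where $b=g_i(c)$. Put $t=2Mt_i$, and let $b'=g_i(c')$ with $c'\neq c$. Then $\cF$ contains
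$$\bs A\big((t\pm\phi)\bs e_b+t\bs e_{b'}\big)=\big(t\pm\tfrac12\phi-\tfrac32|\phi|\big)(\bs e_b+\bs e_{b'}),$$
and hence both $\phi(\bs e_b+\bs e_{b'})$ and $|\phi|(\bs e_b+\bs e_{b'})$. The first shows that $\phi\in\cS_i$; so membership can be tested on a single $c$. Summing the second over $c'$ shows that $|\phi|\in\cS_i$. This gives closure under $\max$ and $\min$.

Now let $b=g_i(c)$ and $b'=g_j(c')$. The space $\cF$ contains
$$\bs A(\bs u_{i,c}+\gamma\bs u_{j,c'})=\chi\,1[b\neq b']\,(\bs e_b+\bs e_{b'}).$$
Summing over $c'$, or over $c$, shows that $\chi\bs e_b$ and $\chi\bs e_{b'}$ belong to $\cF$. Subtracting the displayed map from their sum gives $2\chi\,1[b=b']\,\bs e_b\in\cF$. Since $0\leq\chi\leq2t_i$, both functions in the statement are in $\cS_i$.

At a point with $t_i>0$, the values $\chi/t_i=\psi(1,\gamma t_j/t_i)$, for all $j$ and $\gamma$, determine the ratios $t_j/t_i$, and hence all the $t_j$. The second family of functions then determines $g_i^{-1}g_j$ whenever $t_j>0$. So the functions $\phi/t_i$, with $\phi\in\cS_i$, separate the orbits in $\{t_i>0\}$, and they include the constants. Consequently, an invariant function vanishing on $\{t_i=0\}$ can be interpolated at any two points of $X/G$ by an element of $\cS_i$. Stone's theorem applies.
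\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:approx}]
Let $\Phi_1,\ldots,\Phi_q$ be the coordinates of $\bs\Phi$, normalized to have sum zero. Then
\begin{equation}\label{eq:dec}
\bs\Phi=\sum_{i,c}\phi_{i,c}\,\bs e_{g_i(c)},\qquad\text{where}\quad\phi_{i,c}=t_i\,\Phi_{g_i(c)}.
\end{equation}
Each $\phi_{i,c}$ is continuous and invariant, and vanishes on $\{t_i=0\}$. Approximate it by an element of $\cS_i$.
\end{proof}

\section{\"Ozaydin's theorem}\label{sec:oz}

Let $n\geq1$, $N=(q-1)n$ and $X=G^{*(N+1)}$, so that $X$ and $W^n$ both have dimension $N$. We recall the facts we need from equivariant obstruction theory \cite[Section II.3]{tD}. Cochains have integer values, and $g\in G$ acts on the coefficients by $\mathrm{sgn}(g)^n$.

There are equivariant maps from the $(N-1)$-skeleton of $X$ to $W^n\setminus\{\bs0\}$. The {\em obstruction cocycle} $\omega$ of such a map assigns to each facet the degree of the map on its boundary. It is an equivariant cochain, and the map extends to a nowhere vanishing equivariant map on $X$ if and only if $\omega=0$. As the map varies, $\omega$ runs through one entire class modulo coboundaries of equivariant cochains. All this also holds for the subgroups of $G$. In particular, if a subgroup $H$ fixes a nonzero vector of $W^n$, then comparison with a constant map shows that $\omega$ is the coboundary of an $H$-equivariant cochain.

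\begin{theorem}[\"Ozaydin \cite{Oz}]\label{thm:oz}
If $q$ is not a prime power, there is a continuous equivariant map $X\to W^n\setminus\{\bs 0\}$.
\end{theorem}

We include \"Ozaydin's short argument.

\begin{proof}
A Sylow subgroup $H$ of $G$ is not transitive on $[q]$, since its orbits have prime power size. It therefore fixes a nonzero vector, and $\omega=\delta\alpha$ with $\alpha$ an $H$-equivariant cochain. Summing the translates of $\alpha$ over $G/H$ shows that $[G:H]\,\omega$ is the coboundary of a $G$-equivariant cochain. The indices of the Sylow subgroups have greatest common divisor $1$, so the class of $\omega$ is zero.
\end{proof}

\section{Dutch cheese conjecture}\label{sec:cheese}

We keep $N=(q-1)n$ and $X=G^{*m}$, with $m=N+1$. Every $\bs F\in\cF^n$ is computed by a {\em network}, that is, by a sequence $\bs z_1,\ldots,\bs z_L\in\cF$, with $L\geq1$, such that:
\begin{itemize}
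\item each $\bs z_l$ is a linear combination of the coordinate maps and of $\bs A(\bs z_1),\ldots,\bs A(\bs z_{l-1})$;
\item each of the $n$ components of $\bs F$ is a linear combination of the coordinate maps and of $\bs A(\bs z_1),\ldots,\bs A(\bs z_L)$.
\end{itemize}
The next proposition turns a network into a point set. For Theorem \ref{thm:main}, only the case $\zeta=0$ is needed.

\begin{proposition}\label{prop:count}
Suppose that $\bs F$ has a finite number $\zeta\geq0$ of zeros, that each of them is interior to a facet of $X$, and that $\bs z_1,\ldots,\bs z_L$ take regular values at each of them. Then there is an $\varepsilon>0$ such that, for all large $k$, some pointed system with $n+m+3kL$ equations has at most
$$(\zeta+e^{-\varepsilon k})\,K^{kL}$$
good colorings.
\end{proposition}

\begin{proof}
The construction depends on a number $\eta\in(0,1]$, which is chosen at the end, independently of $k$. The constants in $O(\cdot)$ depend only on $q$ and on the network.

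\smallskip

{\em The system.} Take $qm$ {\em base} unknowns $\bs u_{i,c}$, subject to the $m$ equations
\begin{equation}\label{eq:base}
\bs u_{i,1}+\cdots+\bs u_{i,q}=\bs 0,\qquad i\in[m].
\end{equation}
The $i$th equation says that its $q$ unknowns either all vanish, or have distinct colors and a common magnitude. So the nonzero solutions of \eqref{eq:base} are, up to scaling, the values of the coordinate maps at the points of $X$. We also list the base unknowns as $\bs u_1,\ldots,\bs u_{qm}$.

For $l=1,\ldots,L$ and $\nu=1,\ldots,k$, add a gate with new unknowns, whose output is denoted by $\bs o_{l,\nu}$ and whose input is
\begin{equation}\label{eq:input}
\bs z_{l,\nu}=\hat{\bs z}_l+\sum_{\mu=1}^{qm}\Big(\frac{\eta\nu}k\Big)^\mu\bs u_\mu .
\end{equation}
Here $\hat{\bs z}_l$ is the linear combination defining $\bs z_l$, with the coordinate maps replaced by the base unknowns, and with each $\bs A(\bs z_{l'})$ replaced by
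$$\hat{\bs A}_{l'}=\frac1k\sum_{\nu=1}^k\bs o_{l',\nu}.$$
Define $\hat{\bs F}$ from $\bs F$ by the same replacements, and add the $n$ equations $\hat{\bs F}=\bs 0$. All equations are linear in the unknowns. There are $n+m+3kL$ of them, and the number of unknowns is
$$qm+3(q-1)kL=(q-1)(n+m+3kL)+1,$$
as required.

The system is pointed. Indeed, arrange the equations other than $\hat{\bs F}=\bs0$ in blocks: first \eqref{eq:base}, then the gates by increasing $l$. Each unknown is absent from the blocks preceding its own, and each block has a linear combination in which all its own unknowns have positive coefficients. Add these combinations with rapidly decreasing positive weights.

\smallskip

{\em Patterns.} Consider a nonzero solution. By Lemma \ref{lem:gate}(i) and induction on $l$, the base unknowns do not all vanish. Scale the solution so that they come from a point $x\in X$. The same induction shows that all inputs and outputs, and all $\hat{\bs z}_l$, are $O(1)$.

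Call a gate {\em singular} if its input lies on a wall. Applying the equation of a wall to \eqref{eq:input} gives a polynomial of degree at most $qm$ in $\eta\nu/k$. This polynomial is nonzero, since the $\bs u_\mu$ span $W$. Hence only $O(1)$ gates are singular.

The {\em pattern} of the solution records which gates are singular and, for each other gate, the chamber containing its input. It is determined by the position of $\big((\bs u_\mu)_\mu,(\hat{\bs z}_l)_l\big)\in W^{qm+L}$ with respect to a fixed arrangement of $O(k)$ hyperplanes. The dimension of this space does not depend on $k$, so only $k^{O(1)}$ patterns occur.

\smallskip

{\em Unbalanced solutions.} Fix a pattern. By Lemma \ref{lem:gate}, each nonsingular gate must receive one of $K$ colorings, and this coloring determines a linear map $O_{l,\nu}:W\to W$ sending the input to the output. The average of these $K$ maps is the linear map $A_{l,\nu}$ that agrees with $\bs A$ on the chamber. Call a choice of colorings {\em balanced} if
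$$\Big\|\sum_{\nu:\ (l,\nu)\text{ nonsingular}}(O_{l,\nu}-A_{l,\nu})\Big\|\leq\eta k\qquad\text{for every }l\in[L].$$
If the colorings are chosen uniformly and independently, the summands are independent, centered and uniformly bounded. By Hoeffding's inequality \cite{Ho}, applied to each matrix entry, the proportion of unbalanced choices is $O(e^{-2\varepsilon k})$ for some $\varepsilon=\varepsilon(\eta)>0$.

The base unknowns and the singular gates can be colored in $O(1)$ ways. Summing over the patterns, the number of colorings of unbalanced solutions is at most
$$k^{O(1)}e^{-2\varepsilon k}K^{kL}\leq e^{-\varepsilon k}K^{kL}$$
for large $k$.

\smallskip

{\em Balanced solutions.} Assume that $k\geq1/\eta$. By \eqref{eq:input}, $\bs z_{l,\nu}=\hat{\bs z}_l+O(\eta)$. For a nonsingular gate this gives
$$\bs o_{l,\nu}=\bs A(\bs z_{l,\nu})+(O_{l,\nu}-A_{l,\nu})\bs z_{l,\nu}=\bs A(\hat{\bs z}_l)+(O_{l,\nu}-A_{l,\nu})\hat{\bs z}_l+O(\eta).$$
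The singular gates contribute $O(1/k)$ to $\hat{\bs A}_l$. In a balanced solution we therefore have $\hat{\bs A}_l=\bs A(\hat{\bs z}_l)+O(\eta)$. As $\bs A$ is Lipschitz, induction on $l$ yields
$$\bs z_{l,\nu}=\bs z_l(x)+O(\eta)\qquad\text{and}\qquad\bs F(x)=\hat{\bs F}+O(\eta)=O(\eta).$$

Now choose $\eta$ small. If $\zeta=0$, then $\|\bs F\|$ is bounded away from zero on the compact space $X$, and there is no balanced solution. Otherwise, $x$ is so close to a zero $x_0$ of $\bs F$ that it is interior to the same facet, and that each $\bs z_{l,\nu}$ lies in the chamber of $\bs z_l(x_0)$. The facet fixes the colors of the base unknowns, and the chambers leave $K$ colorings for each gate. So balanced solutions account for at most $\zeta K^{kL}$ colorings.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $n=1$, so that $m=q$. By Theorem \ref{thm:oz}, there is a continuous equivariant map $G^{*q}\to W$ without zeros. By Theorem \ref{thm:approx}, some $\bs F\in\cF$ has no zero either. Fix a network computing $\bs F$, of length $L$, and apply Proposition \ref{prop:count} with $\zeta=0$.

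Write a large integer $d$ as $d=q+3kL+j$, with $0\leq j<3L$. To the system given by the proposition, add $j$ equations, each stating that $q-1$ new unknowns have sum zero. These unknowns are forced to vanish, so the number of good colorings is multiplied by $q^{(q-1)j}$. The result is a pointed system with $d+1$ equations and at most
$$q^{3L(q-1)}\,e^{-\varepsilon k}\,((q-1)!)^{3kL}$$
good colorings. For large $d$, this is at most $e^{-\kappa d}((q-1)!)^d$ with $\kappa=\varepsilon/(4L)$. As explained in Section \ref{sec:gate}, the system provides the required points in $\R^d$.
\end{proof}

\subsection*{Remark:} Together with the lower bound of \cite{As}, this shows that, for a fixed $q$ which is not a prime power, the minimum number of Tverberg partitions is $e^{-\Theta(d)}((q-1)!)^d$. We have not estimated $\kappa$, nor the least dimension in which the conjecture fails.

\section{The topological Dutch cheese conjecture}

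It remains to prove Theorem \ref{thm:equiv}. Call a zero of a map $G^{*(N+1)}\to W^n$ {\em simple} if it is interior to a facet and the map is affine and invertible near it. With $N=(q-1)n$ as before, put
$$B(n)=q!\,((q-1)!)^{N+n}=\Big(\frac{q!}{q^q}\Big)^n|G|^{N+1}.$$
We need two lemmas. The first gets rid of multiple zeros, and the second produces a network to which Proposition \ref{prop:count} applies.

\begin{lemma}\label{lem:simple}
Suppose that some continuous map $f:\Delta^{(d+1)(q-1)}\to\R^d$ has $T<((q-1)!)^d$ unordered Tverberg partitions. Then, for some $n'$, there is a continuous equivariant map $G^{*((q-1)n'+1)}\to W^{n'}$ with fewer than $B(n')$ zeros, all of them simple.
\end{lemma}

\begin{proof}
Put $n=d+1$, and index by $0,\ldots,N$ both the vertices $\bs p_i$ of $\Delta^N$ and the factors of $X=G^{*(N+1)}$. We use the usual test map. For $x\in X$ and a color $b$, let $\lambda_b=\sum t_i$ and $\bs x_b=\sum t_i\bs p_i/\lambda_b$, where both sums are over the $i$ with $g_i(1)=b$. Define
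$$\bs\Phi(x)=\sum_{b:\,\lambda_b>0}\big(\lambda_b,\lambda_bf(\bs x_b)\big)\otimes\bs e_b\in W^n.$$
If $\bs\Phi$ has a zero on the closed facet $(g_0,\ldots,g_N)$, then the coloring $i\mapsto g_i(1)$ is an ordered Tverberg partition. The proportion of such facets is at most
$$\theta=q!\,T/q^{N+1}<(q!/q^q)^n.$$
A small generic equivariant perturbation removes all zeros from the $(N-1)$-skeleton and creates none on the other closed facets. Let $\omega(g_0,\bs g)$, with $\bs g\in G^N$, be the resulting obstruction cocycle. By equivariance, the size $S$ of the support of $\omega(g_0,\cdot)$ does not depend on $g_0$, and $S\leq\theta|G|^N$.

Extend $\bs\Phi$ homogeneously to the cone over $X$. On $G^{*(rN+1)}$, define
$$\bs\Phi_r(x_0,x^1,\ldots,x^r)=\big(\bs\Phi(x_0,x^1),\ldots,\bs\Phi(x_0,x^r)\big)\in W^{rn},$$
where $x_0=(t_0,g_0)$ and each $x^j$ consists of $N$ further factors. At a zero of $\bs\Phi_r$, some $(x_0,x^j)$ is nonzero, which forces $t_0>0$, and then all coordinates are positive. In the chart $t_0=1$ of a facet, $\bs\Phi_r$ is a product map. Its obstruction cocycle is therefore, up to a global sign,
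$$\omega_r(g_0,\bs g^1,\ldots,\bs g^r)=\prod_{j=1}^r\omega(g_0,\bs g^j).$$

Call a {\em line} a set of facets obtained by varying one coordinate. Up to sign, the indicator of a line is the coboundary of a single face of codimension one. If we forget the action of $G$, then $\omega$ is a coboundary, and thus an integer combination of lines. Hence $\omega(g_0,\cdot)-\omega(\mathrm{id},\cdot)$ is an integer combination of lines of $G^N$. Now write
$$\omega_r=\prod_{j}\omega(\mathrm{id},\bs g^j)+\sum_{i=1}^r\ \prod_{j<i}\omega(g_0,\bs g^j)\cdot\big(\omega(g_0,\bs g^i)-\omega(\mathrm{id},\bs g^i)\big)\cdot\prod_{j>i}\omega(\mathrm{id},\bs g^j).$$
The first product does not depend on $g_0$, so it is a combination of $S^r$ lines. Each of the other $r$ terms is a combination of $O(S^r)$ lines, with a constant independent of $r$. Thus $\omega_r=\delta\alpha$, where $\alpha$ has a support of size $O(rS^r)$.

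The cochain $\beta=\sum_{g\in G}g\alpha$ is equivariant, and $\delta\beta=|G|\,\omega_r$. Let $\beta''$ be $\beta/|G|$ rounded toward zero, and put $\beta'=\beta-|G|\beta''$. Both cochains are equivariant. The values of $\beta'$ are less than $|G|$ in absolute value, and its support has size $O(rS^r)$. The integer cocycle $\omega'=\omega_r-\delta\beta''=\delta\beta'/|G|$ is in the class of $\omega_r$, and
$$\sum_\sigma|\omega'(\sigma)|=O(rS^r)=O\big(r\,\theta^r|G|^{rN}\big).$$
For large $r$, this is less than $B(rn)$.

Finally, $\omega'$ is the obstruction cocycle of some equivariant map on the skeleton of codimension one. By Hopf's degree theorem, this map extends over a facet $\sigma$ with exactly $|\omega'(\sigma)|$ zeros, all simple. Do this for one facet in each orbit, and extend by equivariance.
\end{proof}

\begin{lemma}\label{lem:network}
If a continuous equivariant map $\bs\Psi:G^{*(N+1)}\to W^n$ has $\zeta$ zeros, all simple, then some network satisfies the hypotheses of Proposition \ref{prop:count} with the same $\zeta$.
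\end{lemma}

\begin{proof}
The case $\zeta=0$ follows from Theorem \ref{thm:approx}, so assume that the set $Z$ of zeros is not empty. We use the notation of Section \ref{sec:stone}.

\smallskip

We first find $\bs F_0\in\cF^n$ equal to $\bs\Psi$ near $Z$. Near a point $x_0\in Z$, each component of $\bs\Psi$ has the form $\sum_c\lambda_c\bs e_{g_1(c)}$, where the $\lambda_c$ are linear forms in the $t_j$. If $\gamma t_j=\frac32t_1$ at $x_0$, then $\psi(t_1,\gamma t_j)=2t_1-\gamma t_j$ near $x_0$. So each $\lambda_c$ agrees near $x_0$ with some $\tilde\lambda_c\in\cS_1$. By Lemma \ref{lem:lattice}, there is a $\phi\in\cS_1$ that is positive at $x_0$ and negative on the other orbits of $Z$. For large $M$, the function
$$\max\big(-M\phi^+,\min(\tilde\lambda_c,M\phi^+)\big)\in\cS_1$$
equals $\lambda_c$ near $x_0$ and vanishes near the other orbits. Summing over the orbits gives $\bs F_0$. Let $V$ be a compact invariant neighborhood of $Z$, contained in the interiors of the facets, on which $\bs F_0=\bs\Psi$.

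Next, decompose the components of $\bs\Psi-\bs F_0$ as in \eqref{eq:dec}. The functions $\phi_{i,c}$ vanish on $V$. If $\tilde\phi\in\cS_i$ is within $\epsilon$ of $\phi_{i,c}$, put $\epsilon'=\epsilon/\min_Vt_i$. Then
$$(\tilde\phi-\epsilon't_i)^+-(\tilde\phi+\epsilon't_i)^-\in\cS_i$$
vanishes on $V$ and is within $\epsilon+\epsilon'$ of $\phi_{i,c}$. Hence there is an $\bs F\in\cF^n$ that equals $\bs\Psi$ on $V$ and is so close to $\bs\Psi$ elsewhere that it has no other zero. Let $\bs z_1,\ldots,\bs z_L$ be a network computing $\bs F$.

\smallskip

It remains to make the $\bs z_l$ regular at the zeros. As these maps are piecewise linear, there is an open dense subset $\Omega$ of $X$ on which each of them is locally affine and locally stays in one face of the arrangement of walls. Adding small linear combinations of coordinate maps to the components of $\bs F$ preserves the number and the simplicity of the zeros. It can move a given zero to any nearby position, since the coordinate maps span $W$. We may thus assume that all zeros lie in $\Omega$.

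For $l=L,L-1,\ldots,1$ in turn, replace $\bs z_l$ by $\bs z_l+\epsilon\bs u$, where $\bs u$ is a linear combination of coordinate maps that is regular at every zero. Recompute $\bs z_{l+1},\ldots,\bs z_L$ and $\bs F$ by the same formulas as before. On a fixed small neighborhood of a zero, and for all small $\epsilon>0$, the following holds.
\begin{itemize}
\item The maps $\bs z_1,\ldots,\bs z_{l-1}$ are unchanged, so each is affine and stays in one face.
\item The new $\bs z_l$ is affine and lies in a single chamber.
\item The maps $\bs z_{l+1},\ldots,\bs z_L$, made regular at earlier steps, stay in their chambers.
\end{itemize}
Since $\bs A$ is linear on closed chambers, the new $\bs F$ is affine on this neighborhood. It tends to the old one uniformly on $X$ as $\epsilon\to0$. So it has again $\zeta$ zeros, all simple, and $\bs z_l,\ldots,\bs z_L$ are regular at each of them.
\end{proof}

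\begin{proof}[Proof of Theorem \ref{thm:equiv}]
Affine maps are continuous, which gives one implication. Conversely, suppose that the bound fails for some continuous map. Lemmas \ref{lem:simple} and \ref{lem:network} provide, for some $n$, a network to which Proposition \ref{prop:count} applies with $\zeta\leq B(n)-1$. For large $k$ we obtain a pointed system with $d+1$ equations, where $d=n+N+3kL$, and with fewer than
$$B(n)\,K^{kL}=q!\,((q-1)!)^d$$
good colorings. The corresponding points of $\R^d$ have fewer than $((q-1)!)^d$ unordered Tverberg partitions.
\end{proof}

\end{document}
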